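# Linear UMD bounds for singular integrals, and the T(1) theorem under Hörmander's condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every Calderón–Zygmund operator on $\mathbb R^d$ with a Dini kernel has norm at most $C(\beta_{p,X}+\hbar_{p,X})$ on $L^p(\mathbb R^d;X)$. Here $\beta_{p,X}$ is the UMD constant, $\hbar_{p,X}$ is the norm of the Hilbert transform, and $C$ is independent of $p$ and $X$. Symmetric kernels need only $\beta_{p,X}$ and antisymmetric kernels need only $\hbar_{p,X}$. These bounds are optimal for every $X$, and they also hold for convolution operators under Hörmander's condition. In the scalar case we prove the full T(1) theorem under Hörmander's condition.

## 1. Introduction

Let $X$ be a UMD space and $1<p<\infty$. Write $\beta=\beta_{p,X}$ for its UMD constant with real signs, and $\hbar=\hbar_{p,X}$ for the norm of the Hilbert transform on $L^p(\mathbb R;X)$.

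### Previous results

*Dependence on the space.* Burkholder [Bu] and Bourgain [Bo] proved $\hbar\lesssim\beta^2$ and $\beta\lesssim\hbar^2$. Figiel's theorem [Fi] gives the bound $C\beta^2$ for operators with Hölder kernels and $T1=T^t1=0$. A linear bound was conjectured. Pott and Stoica [PS] proved it for $d=1$, symmetric kernels with Hölder exponent greater than $1/2$, and $T1=T^t1\in L^\infty$. Linear comparisons are also known for smooth homogeneous multipliers [GMS], one particular dyadic shift [DP], and orthogonal martingales [OY].

Lorist and van Neerven [LN] recently disproved the conjecture: both quadratic inequalities between $\beta$ and $\hbar$ are sharp. This leaves the question of which quantity does govern the norms of singular integrals.

*Regularity of the kernel.* The Hölder condition in the T(1) theorem of David and Journé [DJ] was weakened to logarithmically weighted conditions by Meyer [Me], Figiel [Fi], and Deng, Yan and Yang [DYY]; see also [GH]. Li [Li] recently reached the pointwise Dini condition in the scalar case. To my knowledge, Hörmander's condition has remained open. The results I know in general UMD spaces require an extra logarithmic weight, even for convolution operators [HW].

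### Hypotheses

We use the maximum norm on $\mathbb R^d$. The Schur norm of a kernel is
$$\|R\|_S=\max\Big\{\sup_x\int|R(x,y)|\,dy,\ \sup_y\int|R(x,y)|\,dx\Big\}.$$
For a Borel function $K$ defined off the diagonal, put
$$\Omega(r,s)=\sup_{|h|,|h'|\le s}\big\|1_{r\le|x-y|<2r}\big(K(x+h,y+h')-K(x,y)\big)\big\|_S .$$
We consider the following conditions.

- **(S)** $\|1_{r\le|x-y|<2r}K\|_S\le A$ for all $r>0$.
- **(H)** $\int_{|x-y|\ge8|h|}\big(|K(x+h,y)-K(x,y)|+|K(y,x+h)-K(y,x)|\big)\,dy\le 2A$ for all $x,h$.
- **(H⁺)** $\sum_{j\ge3}\Omega(2^js,s)\le A$ for all $s>0$.

Condition (H) is Hörmander's condition, and (H⁺) implies it. A standard kernel with modulus of continuity $\omega$ has $\Omega(r,s)\lesssim\omega(2s/r)$. Thus Dini kernels satisfy (S) and (H⁺).

Let $\mathcal S$ be the span of the indicators of standard dyadic cubes. All cubes below are half-open and have indicators in $\mathcal S$. Conditions (S) and (H) give
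$$\int_I\int_{\lambda I\setminus I}|K|\,dy\,dx\le C_\lambda A|I|,\qquad \int_{I^c}\Big|\int_IK(x,y)h(x)\,dx\Big|\,dy\le CA|I|\,\|h\|_\infty\quad\text{if }\int_Ih=0. \tag{1.1}$$
For the first bound, sum (S) over annuli and integrate the resulting logarithm. For the second, subtract $K(c_I,y)$ when $y\notin17I$, where $c_I$ is the centre of $I$.

As in [Fi, PS], operators are initially defined on step functions. So $T$ is a bilinear form $\langle T\phi,\psi\rangle$ on $\mathcal S$, with transpose $T^t$. The T(1) hypotheses are:

- **(T)** $\langle T1_J,1_I\rangle=\int_I\int_JK(x,y)\,dy\,dx$ for disjoint cubes, $|\langle T1_I,1_I\rangle|\le A|I|$ for all cubes, and $T1,T^t1$ have BMO norm at most $A$.

As usual, $T1=b$ means that
$$\langle T1_I,h\rangle+\int_{I^c}\int_IK(x,y)h(x)\,dx\,dy=\int bh \tag{1.2}$$
for every $h\in\mathcal S$ with mean zero supported in a cube $I$. Every $L^2$-bounded operator whose kernel satisfies (S) and (H) satisfies (T), after enlarging $A$.

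### New results

**Theorem A.** *Assume* (S), (H⁺) *and* (T). *For every UMD space $X$ and $1<p<\infty$,*
$$\|T\|_{L^p(\mathbb R^d;X)\to L^p(\mathbb R^d;X)}\le C_dA\cdot\begin{cases}\beta_{p,X}&\text{if }K(y,x)=K(x,y),\\ \hbar_{p,X}&\text{if }K(y,x)=-K(x,y),\\ \beta_{p,X}+\hbar_{p,X}&\text{in general.}\end{cases}$$
*For every $d$, $p$ and $X$, each bound is optimal up to a factor depending only on $d$.*

By [LN], neither term in the last bound can be omitted. The first bound removes the restrictions in [PS] on the dimension, the Hölder exponent and the paraproduct.

**Corollary.** *Let $\|m\|_\infty\le A$. Suppose that $\check m$ agrees away from $0$ with a locally integrable function $k$ such that*
$$\sup_h\int_{|u|\ge2|h|}|k(u+h)-k(u)|\,du\le A.$$
*Then the Fourier multiplier $m$ has norm at most $C_dA(\beta+\hbar)$ on $L^p(\mathbb R^d;X)$. The bound is $C_dA\beta$ for even $m$ and $C_dA\hbar$ for odd $m$.*

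**Theorem B.** *Assume* (S), (H) *and* (T). *Then $\|T\|_{L^2(\mathbb R^d)\to L^2(\mathbb R^d)}\le C_dA$.*

I do not know whether (H) suffices in Theorem A for non-convolution kernels.

Sections 2 and 3 serve both theorems. Section 4 proves Theorem A and the Corollary. Sections 5 and 6 prove Theorem B. Unless stated otherwise, $C$ depends only on $d$.

We may take $T$ and $X$ real, by splitting $T$ into real and imaginary parts. We may also assume $T^t=\pm T$, by splitting it into symmetric and antisymmetric parts. If $K$ is symmetric, so is $T$. If $K$ is antisymmetric, the symmetric part of $T$ has zero kernel, and so has norm at most $A\le A\hbar$.

## 2. A convex function that controls the duality

Let $Z=X_0\oplus Y_0$, where $X_0\subset X$ and $Y_0\subset X^*$ are finite-dimensional. Put
$$\gamma_\pm\big((x,\xi),(x',\xi')\big)=\langle x,\xi'\rangle\pm\langle x',\xi\rangle,\qquad \Phi(x,\xi)=\frac{\|x\|^p}p+\frac{\|\xi\|^{p'}}{p'},$$
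and let $c_+=\beta$, $c_-=\hbar$. A convex function $B:Z\to\mathbb R$ *controls* a bilinear form $\gamma$ if
$$|\gamma(z_1-z_0,z_2-z_0)|\le\sum_{i=0}^2(B-a)(z_i) \tag{2.1}$$
for all $z_0,z_1,z_2\in Z$ and every affine function $a\le B$. This property is preserved by translations and by subtracting affine functions.

**Lemma 2.1.** *The form $\gamma_\pm$ is controlled by a function $B$ with $0\le B\le4c_\pm\Phi$.*

For $\gamma_+$ we use a version of the Bellman function in [PS]. For $\gamma_-$ we use Bourgain's separation of frequencies [Bo], which is also used in [DP].

*Proof. The sign $+$.* Put $q(x,\xi)=\langle x,\xi\rangle$ and
$$U(z)=\inf\Big\{\beta\int_0^1\Phi(\zeta)-\sum_m\int_0^1|q(\Delta_m\zeta)|\Big\}.$$
The infimum is over dyadic step functions $\zeta:[0,1)\to Z$ with mean $z$, and $\Delta_m\zeta$ are their martingale differences. Unconditionality of the Haar system and Young's inequality give $U\ge0$. Constant functions give $U\le\beta\Phi$. Concatenating two functions gives
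$$|q(u)|\le\tfrac12\big(U(z+u)+U(z-u)\big)-U(z).$$
So $U$ is midpoint convex and locally bounded, hence convex. For affine $a\le U$, the same inequality gives
$$|q(z_i-z_j)|\le2(U-a)(z_i)+2(U-a)(z_j).$$
Since $\gamma_+(u,v)=q(u)+q(v)-q(u-v)$, we can take $B=4U$.

*The sign $-$.* The Hilbert transform $H$ on $\mathbb T=\mathbb R/\mathbb Z$ has norm at most $\hbar$ on $L^p(\mathbb T;X)$, by transference [HNVW, Chapter 5]. Put
$$U(z)=\inf\Big\{\hbar\int_{\mathbb T}\Phi(\zeta)-\int_{\mathbb T}\langle Hf,g\rangle\Big\},$$
where $\zeta=(f,g)$ ranges over bounded measurable $Z$-valued functions with mean $z$. Again $0\le U\le\hbar\Phi$.

Let $k\in\{2,3\}$ and $J_i=[i/k,(i+1)/k)$. Given $\zeta_i=(f_i,g_i)$ with means $z_i=(x_i,\xi_i)$, set
$$\zeta^n(t)=(f^n,g^n)(t)=\sum_{i=0}^{k-1}1_{J_i}(t)\,\zeta_i(knt).$$
This function has mean $\bar z=\frac1k\sum z_i$, and $\int\Phi(\zeta^n)=\frac1k\sum\int\Phi(\zeta_i)$.

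If $\phi,\psi\in L^4$ and $\int\phi=0$, then $\phi(n\cdot)\to0$ weakly and
$$H\big(\psi\,\phi(n\cdot)\big)-\psi\,(H\phi)(n\cdot)\to0\quad\text{in }L^2.$$
Both statements are clear for trigonometric polynomials and follow in general by density. Therefore
$$\int\langle Hf^n,g^n\rangle\to\sum_{i,j}h_{ij}\langle x_i,\xi_j\rangle+\frac1k\sum_i\int\langle Hf_i,g_i\rangle,\qquad h_{ij}=\int_{J_j}H1_{J_i}.$$
Taking infima gives
$$\sum_{i,j}h_{ij}\langle x_i,\xi_j\rangle\le\frac1k\sum_iU(z_i)-U(\bar z).$$

The matrix $(h_{ij})$ is antisymmetric and circulant. For $k=2$ it vanishes, so $U$ is convex. For $k=3$ the left side is $h_{01}\gamma_-(z_1-z_0,z_2-z_0)$, and Parseval's formula gives
$$h_{01}=\frac{3\sqrt3}{4\pi^2}\Big(1-\frac1{2^2}+\frac1{4^2}-\frac1{5^2}+\cdots\Big)>\frac1{12}.$$
Interchanging $z_1$ and $z_2$ changes the sign of the left side. For affine $a\le U$, the right side is at most $\frac13\sum(U-a)(z_i)$. So $B=4U$ works. ∎

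The next lemma handles paraproducts. Its first step adapts the Bellman function for the Carleson embedding theorem [NT]. We write $E_m$ for conditional expectation.

**Lemma 2.2.** *Let $D\ge0$ control $\gamma$, with $D(0)=0$. Let $(w_m)_{m=0}^N$ be a $Z$-valued martingale on a finite probability space, with $w_0=0$, and put $\delta_m=w_{m+1}-w_m$. If $(t_m)_{m<N}$ is nonnegative and adapted, and $E_m\sum_{j\ge m}t_j^2\le1$ for all $m$, then*
$$\mathbb E\sum_{m<N}t_m|\gamma(w_m,\delta_m)|\le30\,\mathbb ED(w_N).$$

*Proof.* Put $\phi_m(r)=D(rw_m)$ and $\psi_m(r)=r\phi_m'(r)-\phi_m(r)$, using right derivatives. For $r>0$, the function $\psi_m$ is nonnegative and nondecreasing, and $d\psi_m=r\,d\phi_m'$.

The function $\Psi(s,w)=sD(w/s)$ is jointly convex for $s>0$. For almost every $s\in[1,2]$,
$$-\partial_s\Psi(s,w_m)=\psi_m(1/s)\ge\psi_m(1/2).$$
Let $s_m=1+E_m\sum_{j\ge m}t_j^2\in[1,2]$. Jensen's inequality gives
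$$E_m\Psi(s_{m+1},w_{m+1})\ge\Psi(s_m-t_m^2,w_m)\ge\Psi(s_m,w_m)+t_m^2\psi_m(1/2).$$
Summing, we obtain
$$\mathbb E\sum_mt_m^2\psi_m(1/2)\le\mathbb ED(w_N). \tag{2.2}$$

Now let $h=t_m/6$ and $r\in[1/6,1/3]$. Apply (2.1) to the points $rw_m$, $(r+h)w_m$, $rw_{m+1}$, with an affine function supporting $D$ at $rw_m$. For almost every $r$,
$$hr\,E_m|\gamma(w_m,\delta_m)|\le h\big(\phi_m'(r+h)-\phi_m'(r)\big)+E_mD(rw_{m+1})-D(rw_m).$$
The integral in $r$ of the first term on the right is at most
$$h^2\big(\phi_m'(1/2)-\phi_m'(1/6)\big)\le6h^2\psi_m(1/2).$$
Integrate in $r$, sum in $m$, and use (2.2) and $D(rw_N)\le rD(w_N)$. This gives
$$\tfrac1{144}\,\mathbb E\sum_mt_m|\gamma(w_m,\delta_m)|\le\big(\tfrac16+\tfrac1{24}\big)\mathbb ED(w_N).\qquad∎$$

## 3. Reduction to dyadic cubes

In this section we assume only (S), (H), (T) and $T^t=\pm T$. We use Figiel's expansion [Fi] and the random grids of Nazarov, Treil and Volberg [NTV]; compare [GH].

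Fix $f\in\mathcal S\otimes X$ and $g\in\mathcal S\otimes X^*$, both constant on standard dyadic cubes of side $2^{-N}$. The function $z=(f,g)$ takes values in a space $Z$ as above. Let $\gamma=\gamma_\pm$, and take $B$ from Lemma 2.1.

For $n\le N$, let $\mathcal D_n$ be the standard grid of side $2^{-n}$ translated by $\sum_{n<j\le N}2^{-j}\theta_j$. Here the $\theta_j\in\{0,1\}^d$ are independent and uniform. Let $E_m$ denote averaging over $\mathcal D_m$, and put $z_m=E_mz$ and $\delta_m=z_{m+1}-z_m$.

For $L\in\mathcal D_n$ and $n\le l<N$, define
$$G_l(L)=\int_L\big(B(z_{l+1})-B(z_l)\big)\ge0,\qquad G_l=\sum_{L\in\mathcal D_n}G_l(L).$$
The number $G_l$ does not depend on $n$, and $\sum_lG_l\le\int B(z)$.

When $L\in\mathcal D_n$ is fixed, write $z_L$ for the mean of $z$ on $L$ and put $w_m=z_m-z_L$. Let $D(w)=(B-a)(z_L+w)$, where $a$ is affine and supports $B$ at $z_L$. Then $D$ satisfies the hypotheses of Lemma 2.2, and
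$$|\gamma(u,v)|\le D(u)+D(v),\qquad \int_LD(w_m)=\sum_{l=n}^{m-1}G_l(L). \tag{3.1}$$
Moreover, for $b\in\mathrm{BMO}$ and $n<k\le N$,
$$\sum_{m=n}^{k-1}\Big|\int_Lb\,\gamma(w_m,\delta_m)\Big|\le C\|b\|_{\mathrm{BMO}}\int_LD(w_k). \tag{3.2}$$
Indeed, $b$ may be replaced by $E_{m+1}b-E_mb$ in the $m$-th term. The maximum of this difference on each cube of $\mathcal D_m$, in absolute value and divided by $C\|b\|_{\mathrm{BMO}}$, is an admissible $t_m$ in Lemma 2.2.

Define
$$F_m(x,y)=\gamma(\delta_m(y),\delta_m(x))+\gamma(z_m(y)-z_m(x),\delta_m(x))+\gamma(\delta_m(y),z_m(x)-z_m(y)).$$
This function has mean zero on $I\times J$ for all $I,J\in\mathcal D_m$. On $L\times L$,
$$\begin{aligned}F_m(x,y)={}&\gamma(w_{m+1}(y),w_{m+1}(x))-\gamma(w_m(y),w_m(x))\\&-\gamma(w_m(x),\delta_m(x))-\gamma(\delta_m(y),w_m(y)).\end{aligned} \tag{3.3}$$

**Lemma 3.1.** *For $L\in\mathcal D_n$, a kernel $R$ on $L\times L$, and $n\le m'\le m''<N$,*
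$$\Big|\iint R\sum_{m=m'}^{m''}F_m\Big|\le C\|R\|_S\sum_{l=n}^{m''}G_l(L).$$

*Proof.* The first two terms in (3.3) telescope, and (3.1) bounds the two boundary terms. For the other terms, apply (3.2) to $\int R(\cdot,y)\,dy$ and $\int R(x,\cdot)\,dx$. Both functions are bounded by $\|R\|_S$. ∎

Choose an even Lipschitz function $\eta\ge0$, supported in $1/8\le|u|\le1/2$, such that $\sum_n\eta(2^nu)=1$ for $u\ne0$. Let $\pi(u)=\prod_i(1-|u_i|)_+$ and $\chi=\eta/\pi$, extended by zero. Then $\chi$ is even and Lipschitz. For $L\in\mathcal D_n$, put
$$K_L(x,y)=1_L(x)1_L(y)\,\chi(2^n(x-y))K(x,y),\qquad \mathcal M_L=\iint K_L\sum_{m=n}^{N-1}F_m.$$
By (S), $\|K_L\|_S\le CA$.

**Proposition 3.2.** *We have*
$$2|\langle Tf,g\rangle|\le CA\int B(z)+\sup_\theta\sum_L|\mathcal M_L|.$$

*Proof.* Define a form on $\mathcal S\otimes Z$ by $\mathfrak t(\phi\otimes u,\psi\otimes v)=\langle T\phi,\psi\rangle\gamma(u,v)$. It is symmetric, and $\mathfrak t(z,z)=2\langle Tf,g\rangle$. Let $b=T1$.

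Expand $\mathfrak t(\delta_m,\delta_m)+2\mathfrak t(z_m,\delta_m)$ over cubes of $\mathcal D_m$, and apply (1.2) with $h=1_I\gamma(z_I,\delta_m)$. Since $K$ and $\gamma$ have the same symmetry, we get
$$\begin{aligned}\mathfrak t(z_{m+1},z_{m+1})-\mathfrak t(z_m,z_m)={}&\sum_{I\in\mathcal D_m}\mathfrak t(1_I\delta_m,1_I\delta_m)+2\int b\,\gamma(z_m,\delta_m)\\&+\sum_{I\ne J\in\mathcal D_m}\int_I\int_JKF_m.\end{aligned} \tag{3.4}$$
We have $\|z_m\|_\infty\le2^{md}\|z\|_1$ and $\|\delta_m\|_1\le2\|z\|_1$. By (1.1), the absolute values of the terms in the last sum therefore add up to $O(2^{md})$, uniformly in the grid. Likewise $\mathfrak t(z_m,z_m)\to0$ as $m\to-\infty$. So summing (3.4) over $m<N$ gives $2\langle Tf,g\rangle$.

*Diagonal terms.* For children $I',I''$ of $I$, we have $|\langle T1_{I'},1_{I''}\rangle|\le CA|I|$. By (3.1), $|\mathfrak t(1_I\delta_m,1_I\delta_m)|\le CA\,G_m(I)$. These terms total at most $CA\int B(z)$.

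*Paraproduct terms.* On $L\in\mathcal D_n$,
$$\sum_{m=n}^{N-1}\int_Lb\,\gamma(z_m,\delta_m)=\sum_{m=n}^{N-1}\int_Lb\,\gamma(w_m,\delta_m)+\int_L(b-b_L)\gamma(z_L,z).$$
The last integral is $O(|L|^{-1/2})$ by Cauchy–Schwarz. For very negative $n$, at most $2^d$ cubes $L$ meet the support of $z$. Let $n\to-\infty$ and use (3.2) to obtain the bound $CA\int B(z)$.

*Off-diagonal terms.* Condition on $(\theta_j)_{j>m}$, which determines $\mathcal D_m$ and $F_m$. For $n\le m$, two cubes $I,J\in\mathcal D_m$ lie in the same cube of $\mathcal D_n$ with probability $\pi(2^n(c_I-c_J))$. Also $\sum_{n\le m}\eta(2^n(c_I-c_J))=1$ when $I\ne J$. The expectation of the off-diagonal terms is therefore
$$\mathbb E_\theta\sum_{n<N}\sum_{L\in\mathcal D_n}\sum_{m=n}^{N-1}\iint K_{L,m}F_m.$$
Here $K_{L,m}=\chi(2^n(c_I-c_J))K$ on each $I\times J\subset L\times L$ with $I,J\in\mathcal D_m$, and $K_{L,m}=0$ elsewhere. The rearrangement is justified by the absolute convergence above and the positivity of the weights.

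We claim that
$$\Big|\iint(K_{L,m}-K_L)F_m\Big|\le CA\,2^{n-m}\sum_{l=n}^mG_l(L). \tag{3.5}$$
If $m\ge n+8$, the two cutoffs differ by at most $C2^{n-m}$, and only where $2^{-n-4}\le|x-y|<2^{-n}$. So (S) and Lemma 3.1 apply. If $m<n+8$, both kernels have $L^1$ norm at most $CA|L|$, by (1.1) and (S). In that case (3.1) and (3.3) give
$$\sup_{L\times L}|F_m|\le12\max_LD(w_{m+1})\le\frac C{|L|}\int_LD(w_{m+1}).$$
This proves (3.5). Since $\sum_{n\le l\le m}2^{n-m}\le4$ for each $l$, these errors total at most $CA\int B(z)$. ∎

## 4. Proof of Theorem A and the Corollary

### The upper bounds

Assume (H⁺) and fix a grid. Put $\varepsilon_{n,m}=2A$ for $n\le m<n+8$, and
$$\varepsilon_{n,m}=A2^{n-m}+\sum_{i=1}^4\Omega(2^{-n-i},2^{-m})\qquad(m\ge n+8).$$
These numbers are nonincreasing in $m$, and (H⁺) gives
$$\sum_{n\le l}\varepsilon_{n,l}\le21A\quad\text{for every }l. \tag{4.1}$$

Let $K_L^{(m)}$ be obtained by averaging $K_L$ over each $I\times J$ with $I,J\in\mathcal D_m$. Then
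$$\|K_L-K_L^{(m)}\|_S\le C\varepsilon_{n,m}. \tag{4.2}$$
For $m<n+8$ this follows from (S). Otherwise, put $\tilde K=\chi(2^n(x-y))K$. The difference in (4.2) is pointwise at most $4^d$ times the average of
$$|\tilde K(x+h,y+h')-\tilde K(x,y)|$$
over $|h|,|h'|\le2^{-m}$. This expression is supported in $2^{-n-4}\le|x-y|<2^{-n}$, where it is at most
$$C|K(x+h,y+h')-K(x,y)|+C2^{n-m}|K(x,y)|.$$
This proves (4.2).

Fix $L\in\mathcal D_n$. Partition $\{n,\dots,N-1\}$ into the intervals $[m_j',m_j'']$ on which $2^{-j-1}<\varepsilon_{n,m}\le2^{-j}$. For $m\ge m_j'$, the function $F_m$ is orthogonal to $K_L^{(m_j')}$. Subtract that kernel on the $j$-th interval and apply Lemma 3.1. We obtain
$$|\mathcal M_L|\le C\sum_j2^{-j}\sum_{l=n}^{m_j''}G_l(L)\le C\sum_{l=n}^{N-1}\varepsilon_{n,l}G_l(L),$$
because $l\le m_j''$ implies $2^{-j}<2\varepsilon_{n,l}$.

By (4.1), $\sum_L|\mathcal M_L|\le CA\int B(z)$. Proposition 3.2 and Lemma 2.1 now give
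$$|\langle Tf,g\rangle|\le CAc_\pm\Big(\frac{\|f\|_p^p}p+\frac{\|g\|_{p'}^{p'}}{p'}\Big).$$
Normalizing $f$ and $g$ proves the upper bounds.

### Optimality

The Riesz transform $R_1$ is antisymmetric and has norm at least $\hbar$. To see this, test it on $f(x_1)\phi(\epsilon x_2,\dots,\epsilon x_d)$ and let $\epsilon\to0$.

For the symmetric case we use Bourgain's transference argument. Choose a smooth real function $\sigma$, bounded together with all its derivatives, which takes each of the values $\pm1$ on arbitrarily long intervals in $(0,\infty)$. The multiplier $\sigma(\log\|\xi\|_2)$ defines a symmetric operator $T_+$ with a smooth standard kernel. By de Leeuw transference [HNVW, Chapter 5], the multiplier $\sigma(\log|n|)$ acts on mean-zero $X$-valued trigonometric polynomials with norm at most $\|T_+\|$.

Take finitely many signs $\epsilon_j$ and trigonometric polynomials $d_j(t_1,\dots,t_j)$, each with mean zero in $t_j$. Choose integers $n_1\ll n_2\ll\cdots$ so that the multiplier equals $\epsilon_j$ on the spectrum of
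$$s\mapsto d_j(t_1+n_1s,\dots,t_j+n_js).$$
Applying it in $s$ and integrating in $t$ gives $\|\sum\epsilon_jd_j\|_p\le\|T_+\|\,\|\sum d_j\|_p$. By approximation, this holds for Paley–Walsh martingales. These determine $\beta$ [HNVW, Theorem 4.2.5], so $\|T_+\|\ge\beta$. ∎

### Proof of the Corollary

Let $\phi$ be the $L^1$-normalized indicator of $\{|h|\le r/2\}$. Then
$$\int_{r\le|u|<2r}|k-T\phi|\le A,\qquad\int_{|u|<2r}|T\phi|\le CA,$$
by the kernel condition and the $L^2$ bound respectively. This gives (S) with constant $CA$.

Put $\Delta(e,v)=|k(v+e)-k(v)|$. For $|h|\le2s$, average the inequality
$$\Delta(h,u)\le\Delta(e,u)+\Delta(e-h,u+h)$$
over $|e|\le s$. For $r\ge8s$ we obtain
$$\Omega(r,s)\le Cs^{-d}\int_{|e|\le3s}\int_{3r/4\le|v|\le3r}\Delta(e,v)\,dv\,de.$$
Here $|v|\ge2|e|$, so summing over $r=2^js$ gives (H⁺). Condition (T) follows from $L^2$-boundedness, and Theorem A applies. ∎

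## 5. A martingale inequality

Under (H) alone, the scales at which the kernel is rough may depend on the point $x$, and (4.1) is unavailable. The following inequality replaces it.

Let $(\mathcal F_m)_{m=0}^N$ be a filtration on a finite probability space, with $\mathcal F_N$ the full σ-algebra. Let $\mu_m>0$ be $\mathcal F_m$-measurable, and put $V_m=\sum_{j<m}\mu_j$. For $l\le m$, let $\rho(l,m)\ge0$ be $\mathcal F_m$-measurable. Assume:

- **(R1)** $\rho(l,m)$ is nondecreasing under inclusion of the intervals $[l,m]$. Also $\rho(m,m)=0$, $\rho(m,m+1)^2\le\mu_m$, and $\rho(l,n)\le\rho(l,m)+\rho(m,n)$ for $l\le m\le n$.
- **(R2)** $\mathbb E[\rho(\sigma,\tau)^4\mid\mathcal F_\sigma]\le C_0r^2$ whenever $\sigma\le\tau\le N$ are stopping times with $V_\tau-V_\sigma\le r$.

In this section $C$ depends only on $C_0$.

**Proposition 5.1.** *Let $\kappa_i,\Gamma_i$ be finitely many real random variables, and let $s_i\in\{0,\dots,N\}$. Suppose that*
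$$\sum_{i:\,s_i\le l}|\kappa_i(x)-\kappa_i(x')|\le1 \tag{5.1}$$
*whenever $x,x'$ lie in the same atom of $\mathcal F_l$, and that*
$$|E_m\Gamma_i|\le\rho(s_i,m)^2\qquad(m\ge s_i). \tag{5.2}$$
*Then $\sum_i|\mathbb E\,\kappa_i\Gamma_i|\le C\,\mathbb EV_N$.*

Typically $\rho(l,m)^2$ is at most of the order of $V_m-V_l$, and Step 1 handles that case. For larger values we construct a random measure on the time axis which gains mass where they occur. Because (5.1) holds pointwise, it can be integrated against this random measure.

*Proof.* **Step 1: predicting the $\kappa_i$.** By (5.2), $E_{s_i}\Gamma_i=0$. Subtract the minimum of each $\kappa_i$ and decompose the remainder into multiples of indicators of its level sets. This preserves (5.1). So we may assume $\kappa_i=\alpha_i1_{O_i}$ with weights $\alpha_i>0$.

Fix $i$ and omit it from the notation. Let $p_m=E_m1_O$ and $c_s=1_{\{p_s\ge1/2\}}$. For $m>s$, put
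$$c_m=\begin{cases}1-c_{m-1}&\text{if }|p_m-c_{m-1}|\ge4/5,\\ c_{m-1}&\text{otherwise.}\end{cases}$$
Then $|p_m-c_m|<4/5$ for all $m\ge s$. Hence $c_N=1_O$ and $1_{\{c_m\ne1_O\}}\le5|1_O-p_m|$. Averaging (5.1) over $x'$ gives the pointwise bound
$$\sum_{i:\,s_i\le l}\alpha_i1_{\{c_{i,l}\ne1_{O_i}\}}\le5. \tag{5.3}$$

Let $t_0=s$, and let $t_1<t_2<\cdots$ be the times at which $c$ changes, with $t_k=\infty$ if there is no $k$-th change. For $k\ge1$ with $t_k<\infty$, call
$$[u,v)=[V_{t_{k-1}},V_{t_k})$$
a *run* of weight $\alpha_i$. The run is *final* if $t_{k+1}=\infty$. Put $v'=\infty$ for a final run, and $v'=V_{t_{k+1}}$ otherwise. Runs have two properties.

(a) Every real number belongs to final runs of total weight at most $5$. This follows from (5.3).

(b) Given $\mathcal F_{t_k}$, the run is final with probability at least $3/4$. Indeed, the nonnegative martingale $|p_m-c_{t_k}|$ starts at a value at most $1/5$ and must reach $4/5$ for another change to occur.

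For a quantity $\varphi$ attached to each run, write
$$\Sigma(\varphi)=\mathbb E\sum_i\alpha_i\sum_{k\ge1}1_{\{t_k<\infty\}}\varphi.$$
Properties (a) and (b) give
$$\Sigma(v-u)\le7\,\mathbb EV_N,\qquad\Sigma\big((v'-u)1_{\{v'<\infty\}}\big)\le14\,\mathbb EV_N. \tag{5.4}$$
The second bound follows from the first because $[v,v')$ is itself a run when $v'<\infty$.

Expand $1_O=c_N$ as $c_s$ plus its changes. By (5.2),
$$|\mathbb E\,1_O\Gamma|\le\mathbb E\sum_{k\ge1}1_{\{t_k<\infty\}}\rho(s,t_k)^2.$$
By (R1), $\rho(s,t_k)^2\le2\sum_{j=1}^k2^{k-j}\rho(t_{j-1},t_j)^2$. By (b), $\mathbb P(t_k<\infty\mid\mathcal F_{t_j})\le4^{j-k}$. It therefore suffices to prove
$$\Sigma\big(\rho(t_{k-1},t_k)^2\big)\le C\,\mathbb EV_N. \tag{5.5}$$

**Step 2: change of time.** For $t\ge0$, let $m(t)$ be the largest $m\le N$ with $V_m\le t$. For $t<0$, put $m(t)=0$. These are stopping times because $V_{m+1}$ is $\mathcal F_m$-measurable. Put $\mathcal G_t=\mathcal F_{m(t)}$.

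For a real interval $W=[a,b]$, define
$$\rho(W)=\rho\big(\min\{m(a)+1,m(b)\},\,m(b)\big).$$
This quantity is $\mathcal G_b$-measurable and is nondecreasing under inclusion. By (R2),
$$\mathbb E[\rho(W)^4\mid\mathcal G_a]\le C_0|W|^2. \tag{5.6}$$

For a run $[u,v)$, let $x_j=u+(12/13)^j(v-u)$ for $j\ge0$, and call $W_j=[x_{j+1},x_j]$ its *windows*. Note that $\inf W_j-u=12|W_j|$. If $m(x_{j+1})<m(x_j)$, then $\mu_{m(x_{j+1})}\le x_j-u$. So (R1) gives
$$\rho(t_{k-1},t_k)\le C\sqrt{v-u}+\sum_j\rho(W_j).$$

Let $\ell_\lambda$ be the length of the longest window $W$ with $\rho(W)^2>\lambda|W|$, or $0$ if there is none. Group the windows by the size of $\rho(W)^2/|W|$. For a fixed large $\lambda_0=\lambda_0(C_0)$,
$$\rho(t_{k-1},t_k)\le C\sqrt{v-u}+C\sum_{\lambda=2^j\ge\lambda_0}\sqrt{\lambda\ell_\lambda}.$$
By (5.4) and Minkowski's inequality, (5.5) will follow from
$$\Sigma(\ell_\lambda)\le C\lambda^{-2}\log\lambda\ \mathbb EV_N\qquad(\lambda\ge\lambda_0). \tag{5.7}$$

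Fix $\lambda$ and put $\Lambda=\lambda^2/(16C_0)\ge2$. For a run with $\ell_\lambda>0$, let $W$ be the window defining $\ell_\lambda$. Let $r$ be the power of $2$ with $2|W|\le r<4|W|$. By (5.4), runs with $v-u>\Lambda r$ contribute at most $7\Lambda^{-1}\mathbb EV_N$ to (5.7). We discard them.

Choose a power of two $M$ with $16\Lambda^2\le M<32\Lambda^2$. Divide the remaining runs into $\log_2M$ classes according to the residue of $\log_2r$ modulo $\log_2M$. It suffices to prove, for each class $\mathcal C$, that
$$\Sigma(r1_{\mathcal C})\le C\Lambda^{-1}\mathbb EV_N. \tag{5.8}$$
Only finitely many values of $r$ occur. So in a given class they all have the form $r_0M^j$ with $0\le j<j_0$.

**Step 3: a random measure.** Fix $\vartheta\in[0,r_0M^{j_0})$. The intervals
$$\vartheta+r_0M^j[n,n+1),\qquad n\in\mathbb Z,\quad0\le j\le j_0,$$
are called *blocks*. They form $M$-ary trees. For a block $P=[a,a+r)$ of level $j<j_0$, put
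$$P^*=[a+2r,a+3r],\qquad\mathcal E_P=\{\rho(P^*)^2>\lambda r/4\}.$$
By (5.6), $\mathbb P(\mathcal E_P\mid\mathcal G_{a+2r})\le1/\Lambda$. If $P$ is in the first half of its parent, set $Y_P=1$. Otherwise set
$$Y_P=1+\Lambda\big(1_{\mathcal E_P}-\mathbb P(\mathcal E_P\mid\mathcal G_{a+2r})\big).$$
In both cases $0\le Y_P\le2\Lambda$, the variable $Y_P$ is $\mathcal G_{a+3r}$-measurable, and $\mathbb E[Y_P\mid\mathcal G_{a+2r}]=1$.

Let $Y_1,\dots,Y_M$ be the variables of the children of one block, from left to right. Give the $n$-th child $P$ the factor
$$\Theta_P=\frac{MY_n}n\prod_{j=n+1}^M\Big(1-\frac{Y_j}j\Big). \tag{5.9}$$
This is a biased form of reservoir sampling. The factors have the following properties.

- They are nonnegative. Their average over the children is $1$, by telescoping and $Y_1=1$.
- $\Theta_P\le2Y_P\le4\Lambda$. This is clear for $n>M/2$. For $n\le M/2$, use $\prod_{n<j\le M/2}(1-1/j)=2n/M$.
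- $\mathbb E[\Theta_P\mid\mathcal G_{\inf P^*}]=1$, by integrating out $Y_M,\dots,Y_n$ in that order.
- If $Q$ is the parent of $P$, then $\Theta_P$ is measurable at time $\sup Q+2|P|$. This is no later than $\sup Q+|Q|$, where $Q^*$ begins.

Let $\nu$ be the random measure with density $\prod_{P\ni t}\Theta_P$ at $t$. All such products are over blocks of level less than $j_0$. The first property gives
$$\nu(P)=|P|\prod_{Q\supseteq P}\Theta_Q. \tag{5.10}$$
By the last two properties, the density at $t$ has conditional mean $1$ given $\mathcal G_t$. Since $\{t<V_N\}\in\mathcal G_t$,
$$\mathbb E\,\nu([0,V_N))=\mathbb EV_N. \tag{5.11}$$

**Step 4: charging runs to $\nu$.** Call a run of $\mathcal C$ *caught* if $W\subset P^*$ for a block $P$ of length $r$ in the second half of its parent. For uniformly distributed $\vartheta$, each run of $\mathcal C$ is caught with probability at least $1/4$. The corresponding block lies in $[u,v)$, because $3r<12|W|=\inf W-u$.

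Fix $\vartheta$ and work on an atom of $\mathcal F_{t_k}$ on which the run is caught. There $u,v,r,P$ are constant, and the atom is also an atom of $\mathcal G_v$. The event $\mathcal E_P$ is certain there, since $\rho(W)^2>\lambda r/4$. So $Y_P$ is a constant $Y\ge\Lambda$ on this atom. Put $\nu_t=\mathbb E[\nu(P)\mid\mathcal G_t]$. We claim that
$$\nu_v\ge\tfrac34rY,\qquad\nu_t\le2rY+(t-u)\quad(t\ge v). \tag{5.12}$$

Let $P_1\subset P_2\subset\cdots$ be the proper ancestors of $P$ that occur in (5.10), and put $e_j=\inf P_j^*$. Then $e_j\ge u+M^jr$. In computing $\nu_t$, all factors $\Theta_{P_j}$ with $e_j\ge t$ integrate to $1$, starting from the largest block. If no ancestor factor remains, then $\nu_t\le2rY$. If the largest remaining index is $j\ge1$, then
$$\nu_t\le r(4\Lambda)^{j+1}\le M^jr\le t-u.$$
This proves the upper bound.

For the lower bound, recall that $v-u\le\Lambda r$. So no ancestor factor remains at $t=v$. Also, at most $\Lambda$ later siblings $Q$ of $P$ have $\inf Q^*<v$. Their factors in (5.9) have product at least
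$$(1-4\Lambda/M)^\Lambda\ge\tfrac34.$$
The other factors integrate successively to numbers $1-1/j$, whose product is at least $n/M$. This proves (5.12).

On $\{v'<\infty\}$ we have $\mathbb E[\nu(P)\mid\mathcal F_{t_{k+1}}]=\nu_{v'}$. Using (b) and (5.12), we obtain
$$\begin{aligned}\mathbb E[\nu(P)1_{\rm final}\mid\mathcal F_{t_k}]&=\nu_v-\mathbb E[\nu_{v'}1_{\{v'<\infty\}}\mid\mathcal F_{t_k}]\\&\ge\tfrac14\Lambda r-\mathbb E[(v'-u)1_{\{v'<\infty\}}\mid\mathcal F_{t_k}].\end{aligned}$$
Sum over the caught runs with their weights. By (a), (5.11) and (5.4),
$$\tfrac14\Lambda\,\Sigma(r1_{\rm caught})\le5\,\mathbb E\nu([0,V_N))+14\,\mathbb EV_N=19\,\mathbb EV_N.$$
Averaging over $\vartheta$ gives (5.8). ∎

## 6. Proof of Theorem B

Use Section 3 with $X=\mathbb R$ and $p=2$. Give $Z=\mathbb R^2$ the Euclidean norm, so that $|\gamma(u,v)|\le\|u\|\|v\|$ and $B(z)\le2\|z\|^2$. By Proposition 3.2, it suffices to prove
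$$\sum_{L\subset L_0}|\mathcal M_L|\le CA\int_{L_0}\|z\|^2 \tag{6.1}$$
for every grid and every cube $L_0$ in it. We apply Proposition 5.1 to the dyadic filtration of $L_0$ down to level $N$, with normalized Lebesgue measure.

**The function $\rho$.** Fix $\epsilon>0$. On $I\in\mathcal D_m$, put $\mu_m=\epsilon+\max_I\|\delta_m\|^2$. Then
$$\int_{L_0}V_N\le2^d\int_{L_0}\|z\|^2+O(\epsilon).$$
Define $\Pi(l,m)=\sum_{l\le j<m}\gamma(z_j-z_l,\delta_j)$ and
$$\rho(l,m)=\max_{l\le l'\le m'\le m}\max\Big\{\|z_{m'}-z_{l'}\|,\ |\Pi(l',m')|^{1/2},\ (V_{m'}-V_{l'})^{1/2}\Big\}.$$
Property (R1) follows from the identity
$$\Pi(l,n)=\Pi(l,m)+\Pi(m,n)+\gamma(z_m-z_l,z_n-z_m). \tag{6.2}$$

For (R2), let $z^*$ and $\Pi^*$ be the maxima of $\|z_m-z_\sigma\|$ and $|\Pi(\sigma,m)|$ over $\sigma\le m\le\tau$. By (6.2),
$$\rho(\sigma,\tau)^2\le C\big((z^*)^2+\Pi^*+r\big).$$
On this interval, the square function of $z$ is at most $\sqrt r$, and that of the martingale $\Pi(\sigma,\cdot)$ is at most $z^*\sqrt r$. The Burkholder–Davis–Gundy inequalities give
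$$\mathbb E[(z^*)^4+(\Pi^*)^2\mid\mathcal F_\sigma]\le Cr^2,$$
which proves (R2).

**The variables $\Gamma_i$.** Fix $L\in\mathcal D_n$ with $L\subset L_0$. By (3.3) and the common symmetry of $K_L$ and $\gamma$,
$$\mathcal M_L=\iint K_L(x,y)\big[\gamma(w_N(y),w_N(x))-2\Pi(n,N)(x)\big].$$

For $j\in\mathbb Z$, let $\tau_j(x)$ be the first $m\in[n,N-1]$ such that $\max_I\|w_{m+1}\|>2^j$, where $x\in I\in\mathcal D_m$. Put $\tau_j=N$ if there is none. This is a stopping time, and $\|w_m\|\le2^j$ for $m\le\tau_j$. Set $a_j=w_{\tau_{j+1}}-w_{\tau_j}$.

We have $w_{\tau_j}=0$ for very negative $j$, and $w_{\tau_j}=w_N$ for large $j$. Telescoping gives
$$\gamma(w_N(y),w_N(x))=\sum_j\big[\gamma(w_{\tau_j}(y),a_j(x))+\gamma(a_j(y),w_{\tau_{j+1}}(x))\big].$$
Interchange $x$ and $y$ in the integral of the second term. Then $\mathcal M_L=\iint K_L\Gamma_L$, where
$$\Gamma_L(x,y)=\sum_j\gamma\big(w_{\tau_j}(y)+w_{\tau_{j+1}}(y),\,a_j(x)\big)-2\Pi(n,N)(x).$$
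Now $\|E_ma_j\|\le3\cdot2^j$, and $E_ma_j=0$ unless $\tau_j<m$. If $\tau_j<m$, then
$$2^j<\|w_{\tau_j}\|+\mu_{\tau_j}^{1/2}\le2\rho(n,m).$$
Summing a geometric series, we get
$$|E_m\Gamma_L(\cdot,y)|\le C\rho(n,m)^2\qquad\text{on }L,\text{ for all }y\in L\text{ and }m\ge n. \tag{6.3}$$

**The variables $\kappa_i$.** Let $x,x'\in I\in\mathcal D_l$. We claim that
$$\sum_{L\supseteq I}\int|K_L(x,y)-K_L(x',y)|\,dy\le CA. \tag{6.4}$$
Each of the eight smallest cubes $L$ contributes at most $CA$, by (S). For $L\in\mathcal D_n$ with $n\le l-8$, the contribution is at most
$$CA2^{n-l}+C\int_{2^{-n-4}\le|x-y|<2^{-n}}|K(x,y)-K(x',y)|\,dy.$$
These regions have bounded overlap and satisfy $|x-y|\ge8|x-x'|$. So (H) gives (6.4).

Take as indices the pairs $i=(L,J)$ with $J\subset L\subset L_0$ and $J\in\mathcal D_N$. Let $s_i$ be the level of $L$, and put
$$\kappa_i=E_N\int_JK_L(\cdot,y)\,dy,\qquad\Gamma_i=1_L\,\Gamma_L(\cdot,c_J).$$
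The function $\Gamma_L$ is constant on products of cubes of $\mathcal D_N$, so
$$\mathcal M_L=\sum_J\int_{L_0}\kappa_{(L,J)}\Gamma_{(L,J)}.$$
By (6.4) and (6.3), the variables $\kappa_i/(CA)$ and $\Gamma_i/C$ satisfy (5.1) and (5.2). Proposition 5.1 yields
$$\sum_{L\subset L_0}|\mathcal M_L|\le CA\int_{L_0}V_N.$$
Letting $\epsilon\to0$ gives (6.1). Hence $|\langle Tf,g\rangle|\le CA(\|f\|_2^2+\|g\|_2^2)$, which proves Theorem B. ∎
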